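\documentclass[10pt]{amsart}
\usepackage{amsthm, amsmath, amsfonts, amssymb, enumitem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F_2}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{cora}{Corollary A}
\newtheorem*{problem}{Ergodicity Problem}
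\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Non-ergodicity in higher rank]{Non-ergodicity of mapping class group actions in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $\Sigma$ is a closed surface of genus at least $2$ and $G$ is $\PSL(n,\R)$ with $n\geq 3$, $\PSL(2,\R)^2$, or an adjoint complex semisimple group of rank at least $2$, then every component of the $G$-representation variety of $\Sigma$ meets a domain of discontinuity for the mapping class group. In large genus, the same holds for every adjoint semisimple group of real rank at least $2$ without compact factors. In all these cases, the analogue of Goldman's ergodicity conjecture fails on every component. The main step is a lower bound for the translation lengths of simple closed curves under the holonomy of a high energy harmonic map.
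\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$. For a semisimple Lie group $G$, the mapping class group $\Mod(\Sigma_g)$ acts on the space $\Rep(\Sigma_g,G)$ of conjugacy classes of reductive representations $\pi_1(\Sigma_g)\to G$, and it preserves Goldman's symplectic volume. Two kinds of behaviour are classical. If $G$ is compact, the action is ergodic on each component, by work of Goldman \cite{Go97} and Pickrell-Xia \cite{PX}. On Teichm\"uller space, which is a component for $G=\PSL(2,\R)$, the action is properly discontinuous. Goldman conjectured that for $\PSL(2,\R)$ nothing else happens: the action should be ergodic on every non-Fuchsian component \cite{Go06}.

In higher rank, the role of Teichm\"uller space is played by the Hitchin components and the other higher Teichm\"uller spaces. Much less is known about the remaining components. As far as we know, it has been open whether the action is ergodic on any of them, even for $\PSL(3,\R)$. For the state of the subject, see the surveys \cite{Go06} and \cite{CMS}.

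We show here that it is ergodic on none of them. We prove this in every genus for $\PSL(n,\R)$, for complex groups, and for their products, and in large genus for all groups of higher rank.

The method comes from Sagman and Smillie's disproof of the Labourie Conjecture \cite{SS1}. They used that a harmonic map of high energy resembles a map to Euclidean space, determined by a point in the Hitchin base, and they chose the point so that the Euclidean map is unstable. We choose it so that the Euclidean map stretches every \emph{simple} closed curve. The representations then stretch simple closed curves as well, whatever component they lie in, and this forces the mapping class group to act properly.

\subsection{The ergodicity problem}
From now on, $G$ is a connected semisimple Lie group with trivial center and no compact factors, and rank means real rank. The space $\Rep(\Sigma_g,G)$ is semialgebraic. We give it the Lebesgue measure class of its open dense set of manifold points, which is the class of the symplectic volume where the latter is defined. We call a component ergodic if its stabilizer in $\Mod(\Sigma_g)$ acts ergodically on it.

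\begin{problem}
Suppose that $G$ has rank at least $2$. Which components of $\Rep(\Sigma_g,G)$ are ergodic?
\end{problem}

In rank $1$, ergodic components exist. March\'e-Wolff proved Goldman's conjecture for Euler class $\pm1$ in genus $2$, and found that the component of Euler class $0$ splits in two in that genus \cite{MW}. They also related the conjecture to Bowditch's question of whether every non-Fuchsian representation sends some simple closed curve to a non-hyperbolic element \cite{Bow}. For recent progress in higher genus, see Wan \cite{Wan} and Lin \cite{Lin}.

The standard obstruction to ergodicity is the presence of Anosov representations, which form a domain of discontinuity \cite{L06}, \cite{L08}, \cite{GW}. This rules out two of the three components for $\PSL(3,\R)$, namely the Hitchin component and the one containing Barbot's representations \cite{Bar}. It says nothing about a product of two non-Fuchsian components for $\PSL(2,\R)$, which contains no Anosov representation.

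Following Minsky's work on free groups \cite{Mi}, Tholozan-Wang introduced the larger domain of simple Anosov representations, for which the Anosov property is only required along simple closed geodesics \cite{TW}. They found such representations on the boundary of the Anosov locus for $\SL(2d,\C)$, $d\geq 2$, and Remfort-Aurat found non-Anosov examples in $\mathrm{PU}(2,1)$ \cite{RA}. Both constructions start from special representations into groups of rank $1$, and they do not address a prescribed component.

\subsection{Main result}
Fix a hyperbolic metric on $\Sigma_g$, and write $\ell(\gamma)$ for the length of the geodesic homotopic to a closed curve $\gamma$. Write $\ell_\rho(\gamma)$ for the translation length of $\rho(\gamma)$ on the symmetric space of $G$. Let $\Omega(G)\subset\Rep(\Sigma_g,G)$ be the union of all open sets $V$ for which there is a $c>0$ such that
\[
\ell_\rho(\gamma)\geq c\,\ell(\gamma)\quad\textrm{for all $\rho\in V$ and all simple closed curves $\gamma$.}
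\]
The mapping class group acts properly discontinuously on $\Omega(G)$ (Lemma \ref{lem: proper}).

\begin{thma}
Let $G$ have rank at least $2$. Assume either that every simple factor of $G$ is complex or of the form $\PSL(n,\R)$, or that $g\geq 2(\dim G)^2$. Then every component of $\Rep(\Sigma_g,G)$ meets $\Omega(G)$. In particular, no component is ergodic, and no orbit is dense in a component.
\end{thma}

On the remaining groups in small genus, see Remark \ref{rem: genus}.

One might hope to recover ergodicity by deleting the closure of the Anosov locus. For $\PSL(n,\R)$, we show that this fails on every non-Hitchin component. Simple Borel Anosov representations are defined in section \ref{sec: roots}.

\begin{thm}\label{thm: PSL}
Let $n\geq 3$ and $g\geq 2$. Every non-Hitchin component of $\Rep(\Sigma_g,\PSL(n,\R))$ contains a non-empty open subset of $\Omega(\PSL(n,\R))$ whose points are simple Borel Anosov, but are not Anosov with respect to any proper parabolic subgroup.
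\end{thm}

These representations send every simple closed curve to a matrix whose eigenvalues have distinct moduli. So the analogue of Bowditch's question also has a negative answer in every non-Hitchin component.

Since Theorem A allows products, it has a consequence in rank $1$. Whether or not Goldman's conjecture holds, the Cartesian square of the action is never ergodic.

\begin{cora}
Let $g\geq 2$, and let $\X_1$ and $\X_2$ each be a component of $\Rep(\Sigma_g,\PSL(2,\R))$ or of $\Rep(\Sigma_g,\PSL(2,\C))$. The diagonal action of $\Mod(\Sigma_g)$ on $\X_1\times\X_2$ is properly discontinuous on a non-empty invariant open set.
\end{cora}

\subsection{The case $\PSL(2,\R)^2$}
The mechanism is easiest to see in Corollary A. Let $S$ be a Riemann surface structure on $\Sigma_g$ with canonical bundle $\K$, and let $q$ be a quadratic differential with simple zeros. Every component for $\PSL(2,\R)$ contains a representation whose equivariant harmonic map has Hopf differential $R^2q$. For large $R$, this map stretches the horizontal direction of $q$ and collapses the vertical one. A curve that is uniformly transverse to the vertical foliation therefore has large translation length. We have no control over curves that contain a long, nearly vertical segment.

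Now take a second representation, with Hopf differential $-R^2q$, so that the two directions trade places. A curve escapes control in both factors only if it contains a nearly vertical segment and a nearly horizontal one. For generic $q$, two such segments are long and nearly dense, so they cross. Hence no simple curve escapes.

\subsection{Hitchin rays and the idea of the proof}
For a simple group $G$ of higher rank, we replace $q$ by a differential of degree $h$, where $h\geq 3$ is the Coxeter number of the restricted root system. For $\PSL(n,\R)$, this means that the Higgs field has characteristic polynomial $z^n-q$. The directions that we cannot control are those that the Euclidean model sends into a wall of a Weyl chamber, and they are permuted by the rotation of order $h$. For generic $q$, a long segment in nearly such a direction is forced to cross \emph{itself}. So once again simple curves avoid these directions.

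As in \cite{SS1}, we never analyze the harmonic map at the zeros of $q$. Sagman and Smillie move their variations off the branch locus with a log cut-off. We move our curves off it, one simple root at a time. When a flat geodesic passes through a simple zero, it can be pushed to one of the two sides without turning through a wall of the given type (Lemma \ref{lem: detour}).

Our estimates belong to a well-developed circle of ideas. The approximation by a Euclidean map is a weak form of Mochizuki's asymptotic decoupling \cite{Mo} (see also \cite{SS2}). Our regular paths are a one-root version of the non-critical paths of Katzarkov-Noll-Pandit-Simpson \cite{KNPS}, along which the holonomy was computed in \cite{CL} and \cite{Mo}. In the Hitchin component of $\PSL(3,\R)$, Loftin-Tamburelli-Wolf \cite{LTW} and Reid \cite{Re} found the asymptotic holonomy of each closed curve. It is noted in \cite{LTW} that the limits lie in the domain of discontinuity that Burger-Iozzi-Parreau-Pozzetti constructed in the boundary of that component \cite{BIPP}. What we need, and add, is an estimate that holds at a finite energy, for all simple curves at once, and in every component.

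It remains to find the chosen point of the Hitchin base in the image of each component. In \cite{SS1}, this role is played by the Hitchin section. For complex groups and $\PSL(n,\R)$, we write down explicit Higgs bundles. In large genus, we prove that the Hitchin map is surjective on every component containing a Zariski dense representation (Proposition \ref{prop: onto}).

\subsection{Simple curves at high energy}
We now state the estimate. Suppose that
\begin{equation}\tag{$*$}\label{star}
\textrm{$G$ is simple of rank at least $2$, or a product of two simple groups of rank $1$.}
\end{equation}
In the second case we set $h=2$. Let $\Hit:\Rep(\Sigma_g,G)\to\mathbf{H}_G(S)$ be the Hitchin map, and write $R\cdot b$ for the action of $R>0$ on the Hitchin base that comes from scaling the Higgs field. Each $q\in H^0(S,\K^h)$ determines a point $b(q)\in\mathbf{H}_G(S)$ (section \ref{sec: coxeter}). Up to constants, it is $(0,\dots,0,q)$ in the first case and $(q,-q)$ in the second.

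We call $q$ \emph{generic} if its zeros are simple and no saddle connection of the flat metric $|q|^{2/h}$ has a tangent vector $v\neq 0$ with $q(v)\in\R$. If $q$ has simple zeros, then $e^{i\theta}q$ is generic for all but countably many $\theta$. Let $\lambda$ denote the Jordan projection of $G$.

\begin{thmb}
Let $G$ satisfy \eqref{star} and let $q$ be generic. There are a neighbourhood $U$ of $b(q)$ and constants $R_0,c>0$ with the following property. If $\Hit(\rho)\in R\cdot U$ with $R\geq R_0$, then for every simple closed curve $\gamma$ there is a simple root $\alpha$ such that
\[
\alpha(\lambda(\rho(\gamma)))\geq cR\,\ell(\gamma).
\]
In particular, $\rho\in\Omega(G)$. If $G$ is simple, then the inequality holds for all simple roots, and $\rho$ is simple Borel Anosov.
\end{thmb}

Thus $\Omega(G)$ contains the whole preimage of the far end of an open cone in the Hitchin base. There is no restriction on the genus or on $S$.

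\section{Preliminaries}

\subsection{The domain of discontinuity}
The following argument is standard (compare \cite{L08}, \cite{Mi}, \cite{TW}).

\begin{lem}\label{lem: proper}
The set $\Omega(G)$ is open and invariant, and $\Mod(\Sigma_g)$ acts properly discontinuously on it. Every non-empty open subset of $\Omega(G)$ meets two disjoint invariant open sets.
\end{lem}
\begin{proof}
Invariance holds because a mapping class preserves simplicity and changes $\ell$ by a bounded factor. On a compact set $Z\subset\Omega(G)$, we can use a single constant $c$. Choose finitely many simple closed curves $\gamma_i$ that fill $\Sigma_g$, and let $M$ bound the $\ell_\rho(\gamma_i)$ on $Z$. If $\rho$ and $\rho\circ\psi$ both lie in $Z$, then $\ell(\psi(\gamma_i))\leq M/c$ for all $i$. This leaves finitely many mapping classes $\psi$.

It follows that the quotient of $\Omega(G)$ is Hausdorff and that the orbits are discrete and infinite. A semialgebraic set has finitely many isolated points, so $\Omega(G)$ has none. Hence every non-empty open subset meets two orbits, and we separate these in the quotient.
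\end{proof}

\subsection{Symmetric spaces and roots}\label{sec: roots}
Let $N=G/K$ be the symmetric space, $\g=\kk\oplus\p$ the Cartan decomposition, and $\aaa\subset\p$ a maximal abelian subspace, of dimension $r$. Let $W$ be the Weyl group, $\Delta$ a set of simple restricted roots, and $\aaa^+$ the closed chamber. The Cartan projection $\mu:G\to\aaa^+$ gives the vector-valued distance $\vec d(xK,yK)=\mu(x^{-1}y)$. The Jordan projection is $\lambda(x)=\lim \mu(x^m)/m$, and $|\lambda(x)|$ is the translation length of $x$.

For each $\alpha\in\Delta$, we fix a Tits representation $\tau_\alpha$ (see \cite[section 3]{GGKW}). This is an irreducible real representation of $G$, with an inner product for which $K$ is orthogonal and $\p$ is symmetric. Its highest weight $\chi_\alpha$ has multiplicity one and is orthogonal to all simple roots other than $\alpha$. Every other weight is obtained from $\chi_\alpha-\alpha$ by subtracting simple roots. The two largest singular values of $\tau_\alpha(x)$ satisfy
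\begin{equation}\label{eqn: gap}
\log(\sigma_1/\sigma_2)=\alpha(\mu(x)).
\end{equation}
For $\SL(n,\R)$, one can take the exterior powers.

A representation $\rho$ is \emph{simple Borel Anosov} if for every $\alpha$, the flat bundle of $\tau_\alpha\circ\rho$ has a dominated splitting into a line and a hyperplane over the closure of the simple closed geodesics in $T^1\Sigma_g$ \cite{TW}. By \eqref{eqn: gap} and the Bochi-Gourmelon criterion \cite{BG}, it suffices to have a continuous equivariant map $f:\tilde\Sigma_g\to N$ and $c,M>0$ such that
\begin{equation}\label{eqn: simple anosov}
\alpha(\vec d(f(x),f(y)))\geq c\,d(x,y)-M
\end{equation}
for all $\alpha\in\Delta$ and all $x,y$ on a common lift of a simple closed geodesic.

\subsection{Harmonic maps and $G$-Higgs bundles}\label{sec: higgs}
A $G$-Higgs bundle on $S$ is a holomorphic $K^\C$-bundle $P$ together with $\phi\in H^0(S,\p_P\otimes\K)$, where $\p_P=P\times_{K^\C}\p^\C$. We define $\kk_P$ and $\g_P=\kk_P\oplus\p_P$ in the same way. A reductive representation has an equivariant harmonic map $f:\tilde S\to N$ \cite{C}, and $f$ gives a $G$-Higgs bundle with $df=2\re\phi$. A \emph{frame} at $x\in\tilde S$ is an element of $G$ lying over $f(x)$. In a frame, $\phi$ becomes a $\p^\C$-valued $(1,0)$-form at $x$.

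Let $p_1,\dots,p_r$ be homogeneous generators of the $K^\C$-invariant polynomials on $\p^\C$, with degrees $m_1\leq\dots\leq m_r$. They restrict to generators of the $W$-invariant polynomials on $\aaa^\C$, so they separate $W$-orbits. For a product, we take the generators of the factors. The Hitchin map is
\[
\Hit(\rho)=(p_1(\phi),\dots,p_r(\phi))\in\mathbf{H}_G(S)=\bigoplus_i H^0(S,\K^{m_i}),
\]
and $R\cdot b=(R^{m_i}b_i)_i$. The non-abelian Hodge correspondence is a homeomorphism from $\Rep(\Sigma_g,G)$ to the moduli space of polystable $G$-Higgs bundles \cite{GGM}. The latter is a complex analytic space on which $\Hit$ is holomorphic and proper (see also Remark \ref{rem: properness}).

An element $v\in\p^\C$ is \emph{regular} if $[\kk^\C,v]$ has codimension $r$ in $\p^\C$. We use the following results of Kostant-Rallis \cite{KR}.
\begin{itemize}
\item At a regular element, the differentials of the $p_i$ are linearly independent.
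\item Off the zero set of a certain invariant polynomial, every element is regular and its centralizer in $\p^\C$ consists of semisimple elements. Such elements are said to be \emph{in general position}.
\item Each fiber of $(p_1,\dots,p_r)$ is a finite union of $K^\C$-orbits, all of codimension at least $r$.
\end{itemize}
By the last two points, the irregular elements have codimension at least $2$.

\subsection{The Coxeter plane}\label{sec: coxeter}
Assume \eqref{star}. Split $\Delta$ into two non-empty sets $\Delta_1$ and $\Delta_2$, each made of mutually orthogonal roots, and let $s_j$ be the product of the reflections in $\Delta_j$. There are unit vectors $a_1,a_2\in\aaa^+$, at angle $\pi/h$, such that a simple root vanishes on $a_j$ exactly when it lies in $\Delta_j$. Moreover, $s_j$ preserves their span and acts on it as the reflection fixing $a_j$. For simple $G$ this is in \cite[V.6.2]{Bou}, along with the fact that $m_{r-1}<m_r=h$. For the product it is clear.

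Define $\xi\in\aaa^\C$ by asking that $z\mapsto 2\re(z\xi)$ send $1$ to $a_1$ and $e^{i\pi/h}$ to $a_2$. Then $s_2s_1\xi=e^{2\pi i/h}\xi$, so $p_i(\xi)=0$ unless $m_i=h$. If $m_i=h$, then $p_i(\xi)\neq0$, because $\xi$ has a non-zero component in each simple factor. For $q\in H^0(S,\K^h)$, we set
\[
b(q)=(p_1(\omega\xi),\dots,p_r(\omega\xi)),
\]
where $\omega$ is any local $h$th root of $q$. Each entry is either zero or $p_i(\xi)q$.

Consider the sectors $J_1=\{0<\arg z<2\pi/h\}$ and $J_2=\{|\arg z|<\pi/h\}$ in $\C^*$.

\begin{lem}\label{lem: sector}
If $\alpha\in\Delta_j$ and $z\in J_j$, then the largest eigenvalue of $\tau_\alpha(2\re(z\xi))$ is simple, and its eigenline is the highest weight line.
\end{lem}
\begin{proof}
The two cases are symmetric, so take $j=1$. If $0<\arg z\leq\pi/h$, then $H=2\re(z\xi)$ lies in $\aaa^+$ and $\alpha(H)>0$, and the claim follows from the description of the weights. The rest of $J_1$ is obtained by applying $s_2$, which permutes the weights and fixes $\chi_\alpha$.
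\end{proof}

\section{Simple closed curves at high energy}
In this section we establish Theorem B. Except in Proposition \ref{prop: flat} and Remark \ref{rem: properness}, we assume \eqref{star} and fix a generic $q$, with zero set $B$.

\subsection{The limiting object}
The metric $|q|^{2/h}$ is flat, with cone angle $2\pi+2\pi/h$ at each point of $B$. Let $C\to S$ be the cyclic cover on which $q$ has a tautological $h$th root $\omega$. This is a small cameral cover of $b(q)$ in the terminology of \cite{SS1}. It is connected because the zeros are simple, and $\omega$ makes it a translation surface. Let $C^*$ be the preimage of $S-B$. We will use that in a direction with no saddle connections, every infinite half-trajectory is dense in $C$ \cite[Theorem 1.8]{MT}.

Call a tangent vector $v$ to $S-B$ \emph{$1$-singular} if $q(v)>0$, and \emph{$2$-singular} if $q(v)<0$. If $v\neq 0$ is not $j$-singular, then it has a unique lift to $C^*$ with $\omega(v)\in J_j$.

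\begin{defn}
A piecewise straight unit speed path $\zeta$ in $C^*$ is \emph{$(j,\delta)$-regular} if it stays at distance at least $\delta$ from the zeros of $\omega$, and $\omega(\zeta')$ stays in $J_j$, at angle at least $\delta$ from the boundary. It is \emph{$j$-regular} if this holds for some $\delta>0$.
\end{defn}

For each essential simple closed curve $\gamma$, choose a geodesic representative $\gamma^*$ for the flat metric that is a concatenation of saddle connections. It has no transverse self-crossing in $S-B$. Indeed, the universal cover is $\mathrm{CAT}(0)$, so two lifts that cross transversely at a smooth point meet only there and diverge in both directions. Their endpoints would be linked, which is impossible for a simple curve.

\begin{lem}\label{lem: avoid}
There is a $\delta>0$ such that for every simple closed curve $\gamma$, there is a $j\in\{1,2\}$ for which all saddle connections of $\gamma^*$ make angle at least $\delta$ with the $j$-singular directions. If $h\geq3$, this holds for both values of $j$.
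\end{lem}
\begin{proof}
First let $\beta_m$ be saddle connections in $C$ whose directions converge to a singular direction. After passing to a subsequence, they leave the same zero and their initial directions converge to that of a separatrix $\beta$. As $q$ is generic, $\beta$ is infinite and dense. There are finitely many saddle connections of bounded length, and none is singular, so the lengths of the $\beta_m$ tend to infinity. Hence $\beta_m\to\beta$ on compact time intervals.

Suppose that the lemma fails. If $h=2$, there are simple curves $\gamma_m$ such that $\gamma_m^*$ contains two saddle connections, with directions tending to a $1$-singular and a $2$-singular direction. Let $\beta_m$ and $\beta_m'$ be lifts of these to $C$. If $h\geq3$, there are simple curves $\gamma_m$ such that $\gamma_m^*$ contains a saddle connection with direction tending to a singular one. Let $\beta_m$ and $\beta'_m$ be two of its lifts, with directions differing by $2\pi/h$.

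In both cases, a subsequence converges to two dense separatrices that are not parallel. These cross transversely at a point of $C^*$. So do $\beta_m$ and $\beta'_m$ for large $m$, which gives a transverse self-crossing of $\gamma_m^*$.
\end{proof}

The next lemma takes us around the branch locus. It is essential here that the zeros are simple.

\begin{lem}\label{lem: detour}
For every $\delta\in(0,\pi/h)$ there is a $\delta'>0$ with the following property. If all saddle connections of $\gamma^*$ make angle at least $\delta$ with the $j$-singular directions, then $\gamma^*$ is homotopic to the projection of a closed $(j,\delta')$-regular path. The homotopy moves points a distance bounded independently of $\gamma$.
\end{lem}
\begin{proof}
Choose $r_0$ so that the balls of radius $2r_0$ about the points of $B$ are disjoint embedded cones, and set $\eta=\delta/4<1/2$. Each passage of $\gamma^*$ through the ball of radius $r_0$ about $z\in B$ is either a straight chord or a pair of radii. We modify the passages that come within $\eta r_0$ of $z$, keeping their endpoints fixed.

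For a chord, move the midpoint a distance $\eta r_0$ directly away from $z$, and join it to the endpoints by straight segments. The direction changes by at most $2\eta=\delta/2$, and the new path stays at distance at least $\eta r_0/2$ from $z$.

For a pair of radii, use an angular coordinate $\vartheta\in\R/(2\pi+2\pi/h)\Z$ in which $\gamma^*$ arrives along $\vartheta=0$. Being a geodesic, it leaves along some $\vartheta_0$ in the interval
\[
I=[\pi,\pi+2\pi/h].
\]
Carry the incoming direction around $z$ by parallel transport. Going counterclockwise, it becomes the outward radial direction at $\pi$. Going clockwise, it becomes the one at $-\pi\equiv\pi+2\pi/h$. The $j$-singular outward radii are spaced $2\pi/h$ apart, and they include neither $\vartheta_0$ nor the endpoints of $I$. So $I$ contains exactly one of them, and $\vartheta_0$ is joined to one of the endpoints by an interval containing none.

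Consider the corresponding side of $\gamma^*$, a sector of some angle $\theta\geq \pi$. On it, a single branch of $\omega$ sends both the incoming and the outgoing direction into $J_j$. In particular $\theta-\pi\leq 2\pi/h-2\delta$, so $\theta/2\in[\pi/2,\pi-\delta]$. Move the vertex from $z$ a distance $\eta r_0$ along the bisector of this side, and join it to the endpoints by straight segments. The two directions change by at most $\eta$, and the new path stays at distance at least $\frac12\eta r_0\sin\delta$ from $z$.

Lift each straight piece of the modified curve to $C^*$ so that $\omega$ sends its direction into $J_j$. By construction the lifts agree at every corner, so they form a closed path. It is $(j,\delta')$-regular for $\delta'=\min(\delta/2,\frac12\eta r_0\sin\delta)$.
\end{proof}

\subsection{Convergence under the $\R^+$-action}
Far sharper estimates than the following are proved in \cite{Mo} and \cite{SS2}. We include a short blow-up proof, which gives the uniformity that we need for all $G$. Norms are taken in the hyperbolic metric of $S$.

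\begin{prop}\label{prop: flat}
Let $f_m$ be equivariant harmonic maps for representations $\rho_m$, with Higgs fields $\phi_m$. Suppose that $\Hit(\rho_m)=R_m\cdot b_m$, where $R_m\to\infty$ and $b_m\to b$. Then
\begin{enumerate}[label=(\roman*)]
\item $\sup|df_m|=O(R_m)$ and $\sup|\nabla df_m|=o(R_m^2)$, and
\item if $x_m\to x$ in $S$, then along a subsequence and in suitable frames, $\phi_m(x_m)/R_m$ converges to an $\aaa^\C$-valued form whose invariants are $b(x)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $M_m\to\infty$ be any sequence with $\sup|df_m|=O(M_m)$, and let $x_m$ be any points. Dilate $\tilde S$ by $M_m$ about a lift of $x_m$, and translate $f_m$ so that this lift goes to the base point of $N$. The maps are now uniformly Lipschitz. By elliptic regularity, a subsequence converges smoothly on compact sets to a Lipschitz harmonic map $f:\C\to N$. The Bochner formula reads
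\[
\tfrac12\Delta|df|^2=|\nabla df|^2+2|[f_x,f_y]|^2.
\]
A bounded subharmonic function on $\C$ is constant. So $\nabla df=0$, and the image of $df$ at $0$ is an abelian subspace of $\p$. In a suitable frame, it lies in $\aaa$.

Suppose that $\sup|df_m|/R_m\to\infty$ along a subsequence. Take $M_m=\sup|df_m|$, attained at $x_m$. Then $\partial f(0)$ is a non-zero element of $\aaa^\C$ on which all the $p_i$ vanish, which is impossible. Hence $\sup|df_m|=O(R_m)$, and the other claims follow by taking $M_m=R_m$.
\end{proof}

\begin{remark}\label{rem: properness}
If $\Hit(\rho_m)$ is bounded, then (i) applies to every sequence $R_m\to\infty$, so $|df_m|$ is bounded. This recovers the properness of $\Hit$.
\end{remark}

Let $e_j$ be the unit vector field on $C^*$ such that $\omega(e_j)$ bisects $J_j$.

\begin{cor}\label{cor: flat}
For all $\delta,\epsilon>0$ there are a neighbourhood $U$ of $b(q)$ and an $R_0$ such that the following holds whenever $\Hit(\rho)\in R\cdot U$ and $R\geq R_0$. At every point of $C$ at distance at least $\delta$ from the zeros, $|\nabla(df(e_j))|\leq\epsilon R^2$, and $|\phi/R-\omega\xi|\leq\epsilon$ in some frame.
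\end{cor}
\begin{proof}
Otherwise, apply Proposition \ref{prop: flat} to a sequence of counterexamples with $b_m\to b(q)$ and $R_m\to\infty$. Part (i) gives the first bound. The limit in (ii) has the same invariants as $\omega\xi$, so it equals $\omega\xi$ after we change frames by the normalizer of $\aaa$ in $K$.
\end{proof}

\subsection{Holonomy along regular paths}
Fix $\alpha\in\Delta_j$ and write $\tau=\tau_\alpha$. Through $\tau$, the frames of $f$ define a Euclidean vector bundle on $S$ with a metric connection $\nabla$. We pull it back to $C$. For a tangent vector $v$, let $A(v)$ be the symmetric endomorphism $\tau(df(v))/R$. Where the largest eigenvalue of $A(e_j)$ is simple, let $\mathcal L$ be its eigenline and $\Pi$ the orthogonal projection to $\mathcal L$.

\begin{prop}\label{prop: holonomy}
For every $\delta>0$ there are a neighbourhood $U$ of $b(q)$ and $R_0,c>0$ such that the following holds whenever $\Hit(\rho)\in R\cdot U$ and $R\geq R_0$. Let $\zeta$ be a $(j,\delta)$-regular path of length $T$.
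\begin{enumerate}[label=(\roman*)]
\item If the projection of $\zeta$ lifts to a path from $x$ to $y$ in $\tilde S$, then $\alpha(\vec d(f(x),f(y)))\geq cRT$.
\item If $\zeta$ is closed and projects to $\gamma$, then $\alpha(\lambda(\rho(\gamma)))\geq cRT$. The eigenvalue of $\tau(\rho(\gamma))$ of largest modulus is positive if and only if $\mathcal L$ is orientable along $\zeta$.
\end{enumerate}
\end{prop}
\begin{proof}
The unit vectors $v$ allowed in a $(j,\delta)$-regular path form a compact set. By Lemma \ref{lem: sector}, the matrices $\tau(2\re(\omega(v)\xi))$ all have the same top eigenline, and their two largest eigenvalues differ by at least some $2a>0$. Set $\epsilon=a/8$. By Corollary \ref{cor: flat} and the smooth dependence of a simple eigenline on the matrix, we can choose $U$ and $R_0$ so that, for all these $v$, the line $\mathcal L$ is defined and
\[
|\nabla_v\Pi|\leq\epsilon R,\qquad |[A(v),\Pi]|\leq\epsilon,\qquad \langle A(v)y,y\rangle\leq(\nu-a)|y|^2\ \textrm{ for } y\perp\mathcal L.
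\]
Here $\nu=\nu(v)$ is the value of $\langle A(v)\cdot,\cdot\rangle$ on a unit vector of $\mathcal L$.

Let $F(t)\in G$ be a parallel frame along $\zeta$, so that $F^{-1}F'=df(\zeta')$. In this frame, the transpose of $\tau(F(0)^{-1}F(t))$ is the fundamental solution of
\[
\nabla_{\zeta'}s=RA(\zeta')s.
\]
By \eqref{eqn: gap}, we have to estimate the singular values of this fundamental solution at time $T$.

Split a solution as $s=s_++s_-$, with $s_+=\Pi s$. Since $\nabla\Pi$ exchanges $\mathcal L$ and $\mathcal L^\perp$,
\begin{align*}
\tfrac12(|s_+|^2)'&\geq R\nu|s_+|^2-2\epsilon R|s_+||s_-|,\\
\tfrac12(|s_-|^2)'&\leq R(\nu-a)|s_-|^2+2\epsilon R|s_+||s_-|.
\end{align*}
The splitting depends only on the point of $C^*$, so it is continuous at the corners of $\zeta$. As $4\epsilon<a$, the cone $|s_-|\leq|s_+|$ is preserved in forward time, and the cone $|s_+|\leq|s_-|$ is preserved in backward time. The solution with $s(0)\in\mathcal L$ stays in the first cone. The hyperplane of solutions with $s(T)\perp\mathcal L$ stays in the second. Therefore
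\[
\log\sigma_1\geq R\int_0^T(\nu-2\epsilon)\,dt,\qquad \log\sigma_2\leq R\int_0^T(\nu-a+2\epsilon)\,dt.
\]
This proves (i) with $c=a/2$.

For the inequality in (ii), apply (i) to the iterates of $\zeta$. The return map of the equation is conjugate to the transpose of $\tau(\rho(\gamma))$, so it has a simple eigenvalue $\kappa$ of largest modulus. The forward invariant cone is closed and has interior, so it contains the attracting line. For a non-zero solution starting in that line, $s_+$ is a nowhere vanishing section of $\mathcal L$ over $[0,T]$, and $s_+(T)=\kappa s_+(0)$. The last claim follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $\delta$ from Lemma \ref{lem: avoid}, which we may assume is less than $\pi/h$, and then $\delta'$ from Lemma \ref{lem: detour}. Choose an open $U$ and constants $R_0,c$ so that Proposition \ref{prop: holonomy} holds for $\delta'$ and all simple roots.

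A simple closed curve $\gamma$ is represented by a closed $(j,\delta')$-regular path for some $j$, and for both values of $j$ if $G$ is simple. The flat and hyperbolic metrics on $\tilde S$ are quasi-isometric, so the length of this path is at least a fixed multiple of $\ell(\gamma)$. The inequality now follows from Proposition \ref{prop: holonomy}(ii). It holds uniformly on the open set $\Hit^{-1}(\bigcup_{R\geq R_0}R\cdot U)$, which is therefore contained in $\Omega(G)$.

By Lemma \ref{lem: detour} and the Morse lemma, the lifts of our regular paths follow the corresponding hyperbolic geodesics at a uniformly bounded distance. If $G$ is simple, Proposition \ref{prop: holonomy}(i) then gives \eqref{eqn: simple anosov}, because $f$ and $\vec d$ are Lipschitz.
\end{proof}

\section{Components and the ergodicity problem}
We now place the representations of Theorem B in every component. We treat complex groups and $\PSL(n,\R)$ by hand, proving Theorem \ref{thm: PSL} on the way. After that we turn to arbitrary groups in large genus, and we finish with Theorem A and Corollary A.

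\subsection{Cyclic Higgs bundles}\label{sec: cyclic}
We first describe some $\PSL(n,\R)$-Higgs bundles, as triples $(E,Q,\phi)$. Here $Q$ is a non-degenerate symmetric form on a vector bundle $E$, with values in a line bundle, and $\phi$ is symmetric and traceless.

Let $q\in H^0(S,\K^n)$ have simple zeros, and let $D$ be a sum of distinct zeros, with $D=0$ if $n$ is odd. Let $1_D$ be the canonical section of $\mathcal O(D)$. Set $E=\bigoplus_{i=1}^nL_i$, where
\[
L_i=\K^{\frac{n+1-2i}{2}}\ \textrm{ for } i\leq n/2,\qquad L_i=\K^{\frac{n+1-2i}{2}}(D)\ \textrm{ for } i>n/2.
\]
The form $Q$ pairs $L_i$ with $L_{n+1-i}$ into $\mathcal O(D)$. The Higgs field maps $L_i$ to $L_{i+1}\otimes\K$ by $1$, or by $1_D$ if $i=n/2$, and it maps $L_n$ to $L_1\otimes\K$ by $q/1_D$. Its characteristic polynomial $z^n-q$ is irreducible, so the Higgs bundle is stable.

In the next statement, $h=2$ when $G$ has rank $1$.

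\begin{prop}\label{prop: cyclic}
Let $G$ be $\PSL(2,\R)$ or a complex simple group, and let $q\in H^0(S,\K^h)$ have simple zeros. The image under $\Hit$ of every component of $\Rep(\Sigma_g,G)$ contains $(0,\dots,0,q)$.
\end{prop}
\begin{proof}
Since $q$ is arbitrary, we can ignore non-zero constant factors. For $n=2$, the Higgs bundle above has Euler class $2g-2-\deg D$. This takes all values from $2-2g$ to $2g-2$, and the Euler class determines the component \cite{Go88}.

Let $G$ be complex, so that $K^\C=G$ and $\p^\C=\g$. Let $\sum n_\alpha\alpha$ be the highest root, and recall that $\sum n_\alpha=h-1$. Choose a zero $x_0$ of $q$. Set $D_\alpha=0$ for all simple roots, except that for at most one $\alpha$ with $n_\alpha=1$ we set $D_\alpha=x_0$. Let $D=\sum D_\alpha$. Since $G$ is adjoint, the line bundles $\K^{-1}(D_\alpha)$ define a principal bundle for the maximal torus. Let $\phi$ have component $1_{D_\alpha}$ in each simple root space, and component $q/1_D\in H^0(S,\K^h(-D))$ in the lowest root space. By \cite{Ko}, its invariants are $(0,\dots,0,q)$ up to a non-zero constant.

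Suppose that $\phi$ lay in a reduction to a proper parabolic subgroup. The basic invariants of the Levi factor have degrees $m<h$. Applied to $\phi$, they give holomorphic differentials that are locally constant multiples of $q^{m/h}$. These vanish, since $q$ has a simple zero. Then $\phi$ would be nilpotent, which it is not. So the Higgs bundle is stable.

The topological types of these bundles differ from that of the bundle with $D=0$ by the minuscule coweights, which represent all non-trivial elements of $\pi_1(G)$. The topological type determines the component \cite{Li}.
\end{proof}

\subsection{The components for $\PSL(n,\R)$}
Let $n\geq 3$ and let $q\in H^0(S,\K^n)$ be generic. We will recognize non-Anosov representations by the signs of their eigenvalues, for which we need a supply of regular paths.

\begin{lem}\label{lem: span}
The closed $j$-regular paths span $H_1(C^*,\F)$.
\end{lem}
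\begin{proof}
Choose a direction in $J_j$ with no saddle connections. Given $x,y\in C^*$, the points that can be reached from $x$ by a short $j$-regular segment form a non-empty open set. One of them has an infinite forward trajectory in the chosen direction. This trajectory is dense, so it enters the open set of points from which $y$ can be reached by such a segment. Thus there is a $j$-regular path from $x$ to $y$.

Every loop is homotopic to a zigzag $\zeta_1\beta_1^{-1}\cdots\zeta_m\beta_m^{-1}$ with all $\zeta_i$ and $\beta_i$ $j$-regular. Choose $j$-regular paths $\beta_i'$ from the end of $\beta_i$ to its start. In homology, the zigzag is the sum of $\zeta_1\beta_1'\cdots\zeta_m\beta_m'$ and the loops $\beta_i\beta_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: PSL}]
Fix $x_0\in B$, and take $D=0$, or $D=x_0$ if $n$ is even. Let $(E,Q,\phi)$ be the Higgs bundle of section \ref{sec: cyclic}, built from the constant multiple of $q$ for which $\phi$ has invariants $b(q)$. On $C^*$, its eigenvalues are the diagonal entries of $\omega\xi$, which are the vertices of a regular $n$-gon.

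\emph{Twisting.} The cover $C^*$ is classified by a homomorphism $H_1(S-B)\to\Z/n$ that sends a small loop about a zero to a generator. Let $Y$ be the complement of an open disc containing $B$. Pushing a zero around a loop changes the homomorphism on $H_1(Y)$ by the intersection number with that loop. So we can choose the disc in such a way that $C$ is trivial over $Y$.

Over $Y$, the bundle $E$ is then the $Q$-orthogonal sum of $n$ eigenlines, which we number cyclically around the $n$-gon. Each is an $\mathrm O(1)$-bundle, with a class $w_i\in H:=H^1(Y,\F)=H^1(S,\F)$. The tuple $w=(w_i)$ lies in
\[
\mathcal U=\Big\{u\in H^n:\ \sum_i u_i=0\Big\}.
\]
For $u\in\mathcal U$, view each $u_i$ as an $\mathrm O(1)$-bundle on $S$ that is trivialized near the disc. Tensor the $i$th eigenline with $u_i$ over $Y$, and change nothing over the disc. This gives a $\PSL(n,\R)$-Higgs bundle $(E_u,Q,\phi)$ with the same characteristic polynomial, so it is stable. Let $\rho_u$ be the holonomy of $(E_u,Q,R\phi)$. For large $R$, Theorem B shows that each $\rho_u$ has a neighbourhood in $\Omega(\PSL(n,\R))$ made of simple Borel Anosov representations.

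Over $S-x_0$, the section $1_D$ trivializes the values of $Q$. This lifts $\rho_u$ to a representation $\hat\rho_u:\pi_1(S-x_0)\to\SL(n,\R)$ with holonomy $(-1)^{\deg D}$ around $x_0$. In particular, $\rho_u$ lifts to $\SL(n,\R)$ exactly when $D=0$.

\emph{Topological types.} Let $D=0$ and write $v=w+u$. The bundle $E_u$ is obtained from the sum of the $\mathrm O(1)$-bundles $v_i$ by regluing along $\partial Y$, in a way that does not depend on $u$. So, up to an additive constant, its second Stiefel-Whitney class is
\[
\sum_{i<i'\leq n}v_iv_{i'}=\sum_{i<i'<n}v_iv_{i'},
\]
where we used $\sum v_i=0$ and $v_n^2=0$. The classes $v_1,\dots,v_{n-1}$ vary freely. The expression is a non-constant affine function of $v_1$ unless $v_2+\dots+v_{n-1}=0$. As $|H|\geq16$, each of its two values is taken on at least $15/32$ of $\mathcal U$.

\emph{Signs.} Fix $1\leq k<n$, and let $\Delta_j$ contain the $k$th simple root. By Lemma \ref{lem: span}, finitely many closed $j$-regular paths $\zeta_1,\zeta_2,\dots$ span $H_1(C^*,\F)$. Consider representations $\hat\rho:\pi_1(S-x_0)\to\SL(n,\R)$ with holonomy $(-1)^{\deg D}$ around $x_0$. If every $\Lambda^k\hat\rho(\zeta_i)$ has a simple eigenvalue of largest modulus, we call the list of the signs of these eigenvalues the \emph{$k$-signature} of $\hat\rho$.

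We claim that the lifts of $P_k$-Anosov representations have at most $2|H|$ different $k$-signatures. Choose a hyperbolic metric in which the closed geodesics homotopic in $S$ to the projections of the $\zeta_i$ miss $x_0$. The sign along $\zeta_i$ differs from the sign along its geodesic by a factor independent of $\hat\rho$. The Anosov boundary map gives a line subbundle of the flat bundle of $\Lambda^k\hat\rho$ over $T^1(S-x_0)$, which is parallel along geodesics and is the attracting line over closed ones \cite{GW}. So the signs are determined by its first Stiefel-Whitney class. This class lies in a group of order $2^{2g+1}=2|H|$, which proves the claim.

On the other hand, the proof of Proposition \ref{prop: holonomy} applies to $\hat\rho_u$ with $\tau=\Lambda^k$, using frames in $\SL(n,\R)$. Take $R$ large. In the frames of Corollary \ref{cor: flat}, the $Q$-unit eigenvectors of $\phi$ are close to the standard basis vectors up to sign, and $\mathcal L$ is close to the line spanned by the wedge of the first $k$. Hence along each $\zeta_i$, the bundle $\mathcal L$ is isomorphic as an $\mathrm O(1)$-bundle to the product of the first $k$ eigenlines. By Proposition \ref{prop: holonomy}(ii), the $k$-signature of $\hat\rho_u$ is defined, and it determines the class of this product in $H^1(C^*,\F)$.

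These $k$ eigenvalues are those with the largest real parts in some direction, so they are consecutive on the $n$-gon. Restricting to the $n$ lifts of $Y$, we see that the $k$-signature determines all of the cyclic sums $u_i+\dots+u_{i+k-1}$. Let $k'=\gcd(k,n)$. If these sums vanish for some $u\in\mathcal U$, then $u$ is $k'$-periodic. Moreover $u_1+\dots+u_{k'}=0$, because one of $k/k'$ and $n/k'$ is odd. So each $k$-signature comes from at most $|H|^{k'-1}$ of the $|H|^{n-1}$ elements of $\mathcal U$.

Call $u$ \emph{bad} if, for some $k$, the $k$-signature of $\hat\rho_u$ is that of a $P_k$-Anosov representation. The proportion of bad elements is at most
\[
\sum_{k=1}^{n-1}2|H|^{1+\gcd(k,n)-n}.
\]
This is at most $1/4$ for $n=3$, and at most $(n-1)2^{5-2n}\leq3/8$ for $n\geq4$. If $u$ is not bad, then no representation near $\rho_u$ is Anosov, since signatures are locally constant and lifts can be chosen continuously.

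\emph{Conclusion.} Hitchin proved that there are two non-Hitchin components for $n$ odd and four for $n$ even \cite{Hi}, and Hitchin representations are Anosov \cite{L06}. As $3/8<15/32$, taking $D=0$ gives the required open sets in two non-Hitchin components, distinguished by the Stiefel-Whitney class. For $n$ even, taking $D=x_0$ gives a third, of non-liftable type. Conjugation by a matrix of negative determinant exchanges the two non-liftable classes in $\pi_1(\PSL(n,\R))$, and this gives the fourth.
\end{proof}

\subsection{Surjectivity of the Hitchin map in large genus}
In this subsection, $G$ is any simple group, possibly of rank $1$, and $d=\dim G$. We assume that $g\geq 2d+2$. A general curve of genus $g$ has gonality $\lfloor (g+3)/2\rfloor$ \cite{ACGH}, so we can choose $S$ such that no line bundle of degree at most $d$ has two independent sections.

\begin{prop}\label{prop: onto}
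If a component $\X$ of $\Rep(\Sigma_g,G)$ contains a Zariski dense representation, then $\Hit(\X)=\mathbf H_G(S)$.
\end{prop}

The plan is to deform the Higgs field until it is regular at every point. For a $G$-Higgs bundle $(P,\phi)$, consider the two complexes
\[
\D=(\kk_P\to\p_P\otimes\K),\qquad \D'=(\p_P\to\kk_P\otimes\K),
\]
with differential $\ad\phi$. First order deformations are classified by $\HH^1(\D)$, and obstructions lie in $\HH^2(\D)=\HH^0(\D')^\vee$ \cite{BR}, \cite{GGM}. For a Zariski dense representation, the Higgs bundle is stable, and $\HH^0(\D)$ and $\HH^0(\D')$ vanish because the adjoint flat bundle has no flat sections. So there is a holomorphic family $(P_t,\phi_t)$ in $\X$, parametrized by a ball $\mathcal T$, such that at every $t$ we have $\HH^0(\D')=0$ and the Kodaira-Spencer map is onto $\HH^1(\D)$.

The adjoint Higgs bundles $(\g_P,\ad\phi)$ are semistable of degree $0$. That is, every $\ad\phi$-invariant subsheaf of $\g_P$ has non-positive degree.

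Call $x\in S$ a \emph{base point} of $(P,\phi)$ if some non-zero $s\in H^0(S,\p_P(x))$ commutes with $\phi$. If $x$ is not a base point, then $\HH^2(\D(-x))=0$ by Serre duality, so $\HH^1(\D)$ surjects onto $\p^\C/[\kk^\C,\phi(x)]$. In a local trivialization, this says that
\begin{equation}\label{eqn: ev}
\mathcal T\times K^\C\to\p^\C,\qquad (t,k)\mapsto\mathrm{Ad}_k\,\phi_t(x)
\end{equation}
is a submersion at the given $t$.

\begin{lem}\label{lem: finite}
Each $(P_t,\phi_t)$ has fewer than $d$ base points.
\end{lem}
\begin{proof}
Suppose that there are $d$ distinct base points $x_i$, with sections $s_i$. As $\dim\p<d$, the $s_i$ are dependent over the field of meromorphic functions. Let $s_1,\dots,s_m$ be a minimal dependent subset. The image of $\bigoplus_{i\leq m}\mathcal O(-x_i)\to\p_P$ is killed by $\ad\phi$, so it has non-positive degree. The kernel is therefore a line bundle $L$ with $\deg L\geq-m\geq-d$.

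The components $L\to\mathcal O(-x_i)\subset\mathcal O$ are non-zero sections of $L^{-1}$. By our choice of $S$, they are proportional. Thus $\sum c_is_i=0$ for non-zero constants $c_i$. It follows that $s_1$ has no pole, which contradicts $\HH^0(\D')=0$.
\end{proof}

By Lemma \ref{lem: finite} and \eqref{eqn: ev}, some $\phi_t$ is in general position at some point. Replacing $\mathcal T$ by a smaller ball, we assume that every $\phi_t$ is in general position off a finite set.

\begin{lem}\label{lem: none}
For $t$ in a non-empty open set, $(P_t,\phi_t)$ has no base points.
\end{lem}
\begin{proof}
The spaces of sections in the definition of a base point are locally the kernels of a matrix that is holomorphic in $(t,x)$. So the pairs $(t,x)$ with $x$ a base point form a closed analytic subset of $\mathcal T\times S$. If the lemma fails, this subset projects onto $\mathcal T$. By Sard's theorem, over a smaller ball we can then choose base points $x_t$ and non-zero sections $s_t$ that vary holomorphically.

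Fix $t$ and drop it from the notation. The section $s$ gives a map of complexes $\ad s:\D\to\D'(2x)$, and we claim that it vanishes on $\HH^1$. Represent a tangent vector to $\mathcal T$ by a variation $(\beta,\psi)$ of $(\overline\partial,\phi)$, with $\beta=0$ near $x$. Differentiating the equations for $s_t$ gives
\[
\overline\partial\dot s+[\beta,s]=0,\qquad [\phi,\dot s]+[\psi,s]=0,
\]
where $\dot s$ has at most a double pole at $x$. So $([s,\beta],[s,\psi])$ is the coboundary of $\dot s$, and the claim follows.

Let $\g_0\subset\g_P$ be the kernel subbundle of $\ad s$, and let $\g_1=\g_0^\perp\cong(\g_P/\g_0)^\vee$. Both are $\ad\phi$-invariant, and they split as $\g_i=\kk_i\oplus\p_i$. The sheaf $\g_P/\g_0$ embeds as an invariant subsheaf of $\g_P(x)$, so
\[
\deg\g_1=\deg\g_0\geq-d.
\]
Since $\phi$ is generically in general position, $s$ is generically semisimple. Hence $\g_0$ and $\g_1$ are generically complementary, and $\ad s$ gives injections $\kk_1\to\p_1(x)$ and $\p_1\to\kk_1(x)$. It follows that $\kk_1$ and $\p_1$ have the same rank $m\geq1$, and that $\deg\kk_1\leq\deg\p_1+m$. By Riemann-Roch, the subcomplex $\D_1=(\kk_1\to\p_1\otimes\K)$ of $\D$ satisfies
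\[
\dim\HH^1(\D_1)\geq\deg\p_1-\deg\kk_1+2m(g-1)\geq2g-3.
\]

Now let $\D_0'=(\p_0\to\kk_0\otimes\K)$, and map $\D_1\oplus\D_0'$ to $\D'(2x)$ by $(y,y')\mapsto[s,y]+y'$. This map is injective. Its cokernel is a complex of torsion sheaves of total length
\[
2d-\deg\g_1-\deg\g_0\leq4d.
\]
So the kernel of $\HH^1(\D_1)\to\HH^1(\D'(2x))$ has dimension at most $4d$. But this map factors through $\HH^1(\D)$, and by the claim it is zero. Thus $2g-3\leq4d$, contrary to our assumption on the genus.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: onto}]
Over the open set from Lemma \ref{lem: none}, the map \eqref{eqn: ev} is a submersion for every $x$. So the pairs $(t,x)$ with $\phi_t(x)$ irregular have codimension at least $2$, and some $\phi_t$ is regular at every point of $S$.

For this $t$, the differentials of the $p_i$ identify the cokernel sheaf of $\D$ with $\bigoplus_i\K^{m_i}$. On a curve, $\HH^1$ of a two-term complex surjects onto $H^0$ of its cokernel. Thus the derivative of $\Hit$ at $t$ is surjective, and $\Hit(\X)$ has an interior point. By Remmert's proper mapping theorem, $\Hit(\X)$ is an analytic subset of $\mathbf H_G(S)$, so it is everything.
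\end{proof}

For the other components, we use a theorem of Kim-Pansu.

\begin{thm}[Theorem 1 in \cite{KP}]\label{thm: KP}
Let $g\geq2(\dim G)^2$, and let $\rho:\pi_1(\Sigma_g)\to G$ be a representation that is not a limit of Zariski dense ones. Then the Zariski closure of its image acts transitively by isometries on a Hermitian symmetric space of tube type, and the resulting action of $\pi_1(\Sigma_g)$ is maximal.
\end{thm}

\begin{lem}\label{lem: rigid}
Let $g\geq2(\dim G)^2$. If a component $\X$ contains no Zariski dense representation, then it meets $\Omega(G)$.
\end{lem}
\begin{proof}
Theorem \ref{thm: KP} applies to every $\rho\in\X$. As $\rho$ is reductive, the symmetric space of its Zariski closure is an invariant totally geodesic subspace of $N$. Up to scaling, the Hermitian space is a factor of this subspace. Maximal representations are well-displacing \cite{HS}, so $\ell_\rho\geq\ell/m$ for some positive integer $m$. For each $m$, this inequality defines a closed subset of $\X$. By the Baire category theorem, one of these subsets has non-empty interior.
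\end{proof}

\subsection{Non-ergodicity}

\begin{proof}[Proof of Theorem A]
Write $G=\prod_iG_i$ as a product of simple groups. A component of $\Rep(\Sigma_g,G)$ is a product $\X=\prod_i\X_i$. Projecting to a subproduct does not increase translation lengths. So it is enough to find a subproduct $G'$ for which the corresponding product of components meets $\Omega(G')$.

Since $G$ has rank at least $2$, some subproduct $G'$ satisfies \eqref{star}. If $G'=\PSL(n,\R)$, then Theorem \ref{thm: PSL} handles the non-Hitchin components. For the Hitchin components, $\Hit$ is surjective \cite{Hi}, and we apply Theorem B.

If each factor of $G'$ is complex or $\PSL(2,\R)$, choose a generic $q$. By Proposition \ref{prop: cyclic}, the image of the component contains $R\cdot b(q)$ for every $R$, so Theorem B applies again.

Finally, suppose that $g\geq2(\dim G)^2$. If some $\X_i$ contains no Zariski dense representation, we use Lemma \ref{lem: rigid}. Otherwise, choose $S$ of gonality greater than $\dim G$. By Proposition \ref{prop: onto}, $\Hit$ is surjective on each $\X_i$, and Theorem B applies to $G'$.

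In all cases, $\X$ meets $\Omega(G)$. By Lemma \ref{lem: proper}, $\X$ contains two disjoint non-empty open sets that are invariant under its stabilizer. Both have positive measure, and no orbit meets both.
\end{proof}

\begin{proof}[Proof of Corollary A]
The mapping class group preserves $\X_1$ and $\X_2$, since these components are determined by their topological type \cite{Go88}. Their product is a component for a group $G$ of rank $2$ to which Theorem A applies. Take its intersection with $\Omega(G)$.
\end{proof}

\begin{remark}\label{rem: genus}
We have not proved Theorem A for the remaining groups in small genus. Theorem B has no genus restriction, so the only missing step is to show that each component reaches the required part of the Hitchin base or meets $\Omega(G)$ for another reason. In any genus, a component on which $\Hit$ is surjective for some $S$ is not ergodic, provided that $G$ has rank at least $2$.
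\end{remark}

\end{document}
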